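\documentclass{amsart}

\usepackage{amssymb}

\newtheorem*{introthm}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\def\RR{{\mathbb R}}
\def\AA{{\mathbb A}}
\def\OO{{\mathcal O}}
\def\HH{{\mathcal H}}
\def\XX{{\mathcal X}}
\def\cS{{\mathcal S}}
\def\an{{\rm an}}
\def\Spec{{\rm Spec}}

\begin{document}

\title[Skeleta without quasiprojectivity]
      {Skeleta of Berkovich spaces \\
       without quasiprojectivity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the Berkovich analytification of any separated
scheme or algebraic space of finite type over a complete
non-archimedean field admits a strong deformation retraction
onto a finite simplicial complex.
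This removes the quasiprojectivity hypothesis from a theorem
of Hrushovski and Loeser.
We prove the same for all smooth proper analytic spaces,
algebraic or not, with no assumption on the residue
characteristic or on formal models.
\end{abstract}

\maketitle

\section*{Introduction}

Let $k$ be a complete non-archimedean field, possibly
trivially valued.
A basic problem on the topology of a $k$-analytic space $X$
is to find a {\em skeleton}: a subspace $\Sigma \subset X$
which is homeomorphic to a finite simplicial complex and is
a strong deformation retract of $X$.

In~\cite{Be99}, Berkovich constructs a skeleton for every
compact space having a polystable formal model, and
Thuillier~\cite{Th} treats toroidal embeddings over a trivially
valued field.
Polystable models are not known to exist in general, even for
smooth proper spaces and after extending $k$.
Using alterations, Berkovich nevertheless proves that smooth
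spaces over nontrivially valued fields are locally contractible.

Hrushovski and Loeser~\cite{HL} dispense with models.
They show that $\XX^{\an}$, and every semialgebraic subset of it,
has a skeleton whenever $\XX$ is a {\em quasiprojective\/} variety.
Their proof fibres a blow up of a projective variety in curves,
and so depends on a projective embedding.
Ducros~\cite[3.4.3]{Du3} notes that the hypothesis can likely
be removed, but is needed for the proof.
Our first result removes it for Berkovich spaces,
see Theorem~\ref{algebraic} and Corollary~\ref{subsets}:

\begin{introthm}
Let $\XX$ be a separated scheme, or a separated algebraic space,
of finite type over $k$.
\begin{enumerate}
\item The space $\XX^{\an}$ has a skeleton of dimension at most
  $\dim \XX$. The deformation can be chosen to preserve finitely
  many given semialgebraic subsets.
\item If $\XX$ is proper, then one can achieve in addition that every
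  trajectory lies in a member of a given open cover of $\XX^{\an}$.
\item Every semialgebraic subset of $\XX^{\an}$ has a skeleton.
\end{enumerate}
\end{introthm}

No assumption is made on the singularities.
Thus the theorem covers, for example, complete varieties
without nontrivial line bundles, and separated quotient spaces and
moduli spaces that are not schemes.

The proof uses the results of~\cite{HL} only on affine charts.
In the smooth case, it is not even necessary that the transition
maps be algebraic.
This gives skeleta for spaces that need not come from any
algebraic variety, see Theorem~\ref{smooth}:

\begin{introthm}
Let $X$ be a smooth proper $k$-analytic space or, more generally,
a compact Hausdorff $k$-analytic space which is locally isomorphic
to analytic domains in smooth spaces.
\begin{enumerate}
\item The space $X$ has a skeleton of dimension at most $\dim X$
  consisting of Abhyankar points.
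\item The deformation can be chosen to preserve finitely many given
  compact analytic domains, and such that every trajectory lies in
  a member of a given open cover of $X$.
\end{enumerate}
\end{introthm}

Let us indicate the difficulty in the case of two charts with local
skeleta $\Upsilon_1$ and $\Upsilon_2$.
As observed in~\cite[Sec.~11.1]{HL}, a retraction can be required
to fix a given skeleton, so we may assume
$\Upsilon_1 \subset \Upsilon_2$ on the overlap.
Slow down the first deformation near the edge of its chart, and
let the second one follow.
This moves the space into a polyhedron, but it is not a retraction:
in the transition zone, the first step moves
$\Upsilon_2 \setminus \Upsilon_1$.
Enlarging $\Upsilon_1$ does not help, because it forces us to
enlarge $\Upsilon_2$ again.

In Section~\ref{gluing} we break this circle.
We place the transition at a generic level, and we run the local
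deformations a second time, now starting on the polyhedron.
There a metric is available, and we let the width of the
transition zone shrink like the square root of the distance to the
intended skeleton.
Section~\ref{local} provides the local data, and
Sections~\ref{algsec} and~\ref{smoothsec} prove the two theorems.

Our statements concern Berkovich spaces.
In the quasiprojective case, \cite[Thm.~11.1.1]{HL} has further
features: the deformation is pro-definable on the stable completion,
it preserves given functions exactly, and the final retraction is
constant along trajectories.
We do not extend these refinements.
On compact spaces, our control of the trajectories preserves finitely
many continuous functions up to an arbitrarily small error.

\section{Gluing deformation retractions}
\label{gluing}

This section is purely topological.
We give conditions under which finitely many local deformation
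retractions yield a global one.

Put $I := [0,1]$.
A {\em deformation\/} of a space $Y$ is a continuous map
$h \colon I \times Y \to Y$ with $h(0,y) = y$; its
{\em trajectories\/} are the paths $t \mapsto h(t,y)$.
It {\em preserves\/} a function if this function is constant on
every trajectory, and it preserves a subset if it preserves its
characteristic function.
It {\em fixes\/} a subset if the trajectories starting there are
constant.
A {\em strong deformation retraction\/} onto $\Sigma$ is a
deformation that fixes $\Sigma$ and ends in $\Sigma$.

We need two facts on real semialgebraic sets,
see~\cite[Thms.~9.2.1 and~9.3.2]{BCR}.
A compact one has a finite triangulation compatible with finitely
many given semialgebraic subsets.
Secondly, by Hardt's theorem, for a continuous semialgebraic function
$\varphi \colon P \to \RR$ there is a finite set of values such that
over any interval $J$ avoiding them, we have
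$\varphi^{-1}(J) \cong T \times J$ over $J$, and finitely many given
semialgebraic subsets correspond to subsets of the form $T' \times J$.

\begin{definition}\label{nested}
Let $X$ be a compact Hausdorff space, and $\cS$ a finite family of
subsets of $X$.
A {\em nested system\/} for $(X,\cS)$ consists of continuous
functions $\varphi_1, \ldots, \varphi_m \colon X \to [0,3]$ and
strong deformation retractions $h_i$ of the open sets
$U_i := \{\varphi_i < 3\}$ onto subsets $\Upsilon_i \subset U_i$
such that:
\begin{enumerate}
\item[(a)] The sets $\{\varphi_i < 1\}$ cover $X$.
\item[(b)] Each $h_i$ preserves all $\varphi_j$ and all $S \in \cS$.
\item[(c)] We have $\Upsilon_j \cap U_i \subset \Upsilon_i$ for $j < i$.
\item[(d)] Put $Q_i := \Upsilon_i \cap \{\varphi_i \le 2\}$ and
  $P := Q_1 \cup \ldots \cup Q_m$. There is a continuous injection
  $e \colon P \to \RR^N$, having the $\varphi_j$ among its coordinates,
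  such that all $e(Q_i)$ and $e(S \cap P)$, where $S \in \cS$, are
  semialgebraic.
\end{enumerate}
\end{definition}

As a retract, $\Upsilon_i$ is closed in $U_i$.
Hence the $Q_i$ are compact.
We identify $P$ with $e(P)$ and write $d$ for its euclidean metric.
The functions $\varphi_j$ are $1$-Lipschitz on~$P$.

\begin{theorem}\label{glue}
Given a nested system for $(X,\cS)$, there is a strong deformation
retraction of $X$ onto a compact semialgebraic subset
$\Sigma \subset P$ such that all $S \in \cS$ are preserved and every
trajectory lies in one of the $U_i$.
\end{theorem}

\begin{proof}
We may assume $X \ne \emptyset$.
By Hardt's theorem, we can choose successively
$b_1, \ldots, b_m \in (1,2)$, and then $\delta > 0$, such that
$b_j - \delta > 1$ holds and $\varphi_j \colon P \to \RR$ is trivial over
$[b_j - \delta, b_j]$, compatibly with the sets
\begin{equation}\label{compatible}
Q_1, \ldots, Q_m,
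\qquad
S \cap P \ \ (S \in \cS),
\qquad
P \cap \{\varphi_l \ge b_l\} \ \ (l < j).
\end{equation}
For $0 \le \eta \le \delta$, put
$$
\Sigma^{\eta} := \bigcap_{j=1}^{m}
\bigl( Q_j \cup \{x \in X; \; \varphi_j(x) \ge b_j - \eta\} \bigr),
\qquad
\Sigma := \Sigma^0 .
$$
By~(a), these sets lie in $P$. They are compact and semialgebraic.

\smallskip
\noindent
{\em Step 1: Deforming $X$ into $\Sigma^{\eta}$.}
For $0 < \eta \le \delta$ and $x \in X$, set
$$
\tau_i^{\eta}(x) :=
\min \Bigl( 1, \frac{\max(0, \, b_i - \varphi_i(x))}{\eta} \Bigr).
$$
Define $h_i^{\eta}(t,x) := h_i(t \tau_i^{\eta}(x), x)$ for $x \in U_i$,
and $h_i^{\eta}(t,x) := x$ for $\varphi_i(x) > b_i$.
The two definitions agree on the overlap of these open sets.
So $h_i^{\eta}$ is a deformation of $X$, continuous in $(\eta,t,x)$.

Let $F^{\eta}$ be the deformation obtained by running
$h_1^{\eta}, \ldots, h_m^{\eta}$ in this order.
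It preserves the $\varphi_j$ and the $S \in \cS$.
It fixes $\Sigma$, because for each $i$ a point of $\Sigma$ lies in
$Q_i$ or has $\tau_i^{\eta} = 0$.
Moreover, it ends in $\Sigma^{\eta}$.
Indeed, if $\varphi_j(x) < b_j - \eta$ holds, then the $j$-th step
moves the point into $Q_j$, and by~(c) the later steps fix it.

\smallskip
\noindent
{\em Step 2: Pushing $\Sigma^{\eta}$ into $\Sigma$.}
For $0 \le \theta \le \delta/2$, consider the self map
$$
c_j^{\theta}(s) := \min \bigl( b_j, \max(s, \, 2s - b_j + 2\theta) \bigr)
$$
of $[b_j - \delta, b_j]$.
It fixes both end points, sends $[b_j - \theta, b_j]$ to $b_j$, and is
the identity for $\theta = 0$.
In terms of the trivialization of $\varphi_j$, put
$$
g_j^{\theta}(t,(y,s)) := \bigl( y, \, (1-t)s + t c_j^{\theta}(s) \bigr),
$$
and extend by the identity to a deformation of $P$.
This is continuous also in $\theta$, and it preserves the
sets~(\ref{compatible}).
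By compactness, the maximal displacement
$$
\omega(\theta) := \max_{j,t,x} \, d(g_j^{\theta}(t,x), x)
$$
is continuous in $\theta$, and we have $\omega(0) = 0$.

Define $\theta_1 := \eta$ and $\theta_{j+1} := \theta_j + \omega(\theta_j)$.
These are continuous functions of $\eta$ near $0$, and they vanish at $0$.
Fix $\eta_0 > 0$ such that $\theta_{m+1} \le \delta/2$ holds for all
$\eta \le \eta_0$.
For such $\eta$, let $G^{\eta}$ be the deformation of $P$ obtained by
running $g_1^{\theta_1}, \ldots, g_m^{\theta_m}$ in this order.
It preserves the $Q_i$ and the $S \in \cS$, and it displaces points
by at most~$\theta_{m+1}$.

We claim that $G^{\eta}$ moves every $x \in \Sigma^{\eta}$ into $\Sigma$.
Fix $j$.
If $x$ lies in $Q_j$, it stays there.
Otherwise $\varphi_j(x) \ge b_j - \eta$ holds.
The first $j-1$ steps displace $x$ by at most $\theta_j - \eta$, so
after them we have $\varphi_j \ge b_j - \theta_j$.
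The $j$-th step achieves $\varphi_j \ge b_j$, and the later steps
preserve this inequality.
This proves the claim; in particular, $\Sigma$ is not empty.
Note that $G^{\eta}$ need not fix $\Sigma$.

\smallskip
\noindent
{\em Step 3: Letting $\eta$ depend on the point.}
For $x \in P$, put
$$
\nu(x) := \min \bigl( \eta_0, \sqrt{d(x,\Sigma)} \bigr).
$$
We define a map $E \colon I \times P \to X$.
For $x \in \Sigma$, the path $E(\cdot,x)$ is constant.
For $x \notin \Sigma$, it is the trajectory of $x$ under $F^{\nu(x)}$,
followed by the trajectory of its end point under $G^{\nu(x)}$.
By Steps~1 and~2, the map $E$ ends in $\Sigma$ and is continuous on
$I \times (P \setminus \Sigma)$.

To obtain continuity everywhere, let $x \in P \setminus \Sigma$ tend to
$z \in \Sigma$.
We have to show that the whole path $E(\cdot,x)$ eventually lies in any
given neighbourhood of $z$.
Put $x_0 := x$, and let $x_i$ be the end point of the $i$-th piece
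$h_i^{\nu(x)}(\cdot, x_{i-1})$.
Assuming $x_{i-1} \to z$, we check that this piece tends to $z$.

If $z \in Q_i$ holds, then $h_i$ fixes $z$, and the assertion follows
from compactness of~$I$.
Suppose $z \notin Q_i$.
Let $y \in \Sigma$ be a point nearest to $x$.
Then $y$ tends to $z$, so eventually $y \notin Q_i$, and hence
$\varphi_i(y) \ge b_i$.
This gives $b_i - \varphi_i(x) \le d(x,\Sigma)$.
Since $\varphi_i(x_{i-1})$ equals $\varphi_i(x)$, we eventually have
$$
\tau_i^{\nu(x)}(x_{i-1})
\; \le \;
\frac{d(x,\Sigma)}{\nu(x)}
\; = \;
\sqrt{d(x,\Sigma)}
\; \longrightarrow \; 0 .
$$
For $z \in U_i$, we conclude by continuity of $h_i$ at $(0,z)$.
For $z \notin U_i$, the piece is eventually constant.

By induction, the first part of $E(\cdot,x)$ tends to $z$.
The second part starts at $x_m \in P$ and stays within distance
$\theta_{m+1}(\nu(x)) \to 0$ of this point.
Thus $E$ is continuous.

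Finally, $F^{\eta_0}$ followed by $E$ is a strong deformation retraction
of $X$ onto $\Sigma$, and it preserves all $S \in \cS$.
Along a trajectory, each $\varphi_i$ differs from its initial value by at
most $\delta/2$. By~(a), the trajectory lies in some $U_i$.
\end{proof}

\section{Local skeleta}
\label{local}

Here we extract from~\cite{HL} what we need on affine charts.
Then we give a criterion for a deformation to fix a local skeleton;
it will provide condition~\ref{nested}~(c).

Let $V$ be an affine scheme of finite type over $k$.
For a tuple $g = (g_1, \ldots, g_r)$ in $\OO(V)$, we write
$|g| \colon V^{\an} \to \RR_{\ge 0}^r$ for the map with coordinates
$|g_a|$.
A subset of $V^{\an}$ is {\em semialgebraic\/} if it is a finite boolean
combination of sets $\{|f| \le c |f'|\}$ with $f,f' \in \OO(V)$ and
$c \in \RR_{\ge 0}$.
A subset of $\RR_{\ge 0}^r$ is {\em piecewise monomial\/} if it is a finite
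boolean combination of sets $\{c x^u \le c' x^v\}$ with
$c,c' \in \RR_{\ge 0}$ and $u,v \in \mathbb{N}^r$.

\begin{definition}
A function $V^{\an} \to \RR$ is {\em tame\/} if it is of the form
$\Psi \circ |g|$ with a tuple $g$ in $\OO(V)$ and a real semialgebraic,
not necessarily continuous, function~$\Psi$.
\end{definition}

We use the theory of algebraically closed nontrivially valued fields,
with the elements of $k$ and all real values as parameters.
By quantifier elimination, definable subsets of $V$ correspond to
semialgebraic subsets of $V^{\an}$.
Moreover, a definable map from $V$ to the value sort is piecewise of the
form $c|f/f'|^q$ with $q$ rational, and so it induces a tame function.
See~\cite{Du2} for an account of this dictionary.

\begin{proposition}[Hrushovski--Loeser]\label{HLinput}
Given finitely many tame functions on $V^{\an}$, there are a strong
deformation retraction $h$ of $V^{\an}$ onto a closed subset $\Upsilon$
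preserving them, and a tuple $f$ in $\OO(V)$, such that:
\begin{enumerate}
\item For every Zariski open $V_0 \subset V$, trajectories starting in
  $V_0^{\an}$ stay in $V_0^{\an}$.
\item For every tuple $g$ in $\OO(V)$, the set $|g|(\Upsilon)$ is
  piecewise monomial of dimension at most $\dim V$.
\item The map $|f|$ is injective on $\Upsilon$.
\item If $W \subset V$ is an irreducible component and
  $O \subset \Upsilon \cap W^{\an}$ is open and nonempty, then $|f|(O)$
  contains a piecewise monomial set of dimension $\dim W$.
\end{enumerate}
\end{proposition}

\begin{proof}
We may assume that $V$ is reduced, and that the given functions are
absolute values of regular functions.
Let $\widehat{V}$ be the stable completion, and $\Gamma_{\infty}$ the
value sort.
By~\cite[Thm.~11.1.1]{HL}, there is a pro-definable strong deformation
retraction of $\widehat{V}$ which preserves the given functions and maps
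$\widehat{V}_0$ into itself for every Zariski open $V_0 \subset V$.
Its image $Y$ is definably homeomorphic to a definable subset of a finite
power of $\Gamma_{\infty}$, and $Y \cap \widehat{W}$ has dimension
$\dim W$ at each of its points, for every irreducible component $W$.
By~\cite[Thm.~6.2.8]{HL}, there are a finite definable set $w$ and a
definable map $\alpha \colon V \to \Gamma_{\infty}^w$ whose canonical
extension to $\widehat{V}$ is injective on $Y$.

Let $L$ be a maximally complete algebraically closed extension of $k$ with
full real value group.
Restriction of types is a continuous surjection
$\pi \colon \widehat{V}(L) \to V^{\an}$, and the deformation descends to a
strong deformation retraction of $V^{\an}$ onto
$\Upsilon := \pi(Y(L))$, see~\cite[Cor.~14.1.6 and Thm.~14.2.1]{HL}.
This gives~(1). It also gives~(2), because $|g|(\Upsilon)$ is the set of real
points of a definable image of $Y$.

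It remains to eliminate the Galois action on $w$.
Let $\Pi$ be the group of permutations of $w$ induced by the automorphisms
of a universal domain over our parameters.
Number the elements of $w$, and let $\beta(x)$ be the lexicographically
smallest member of the orbit $\Pi \cdot \alpha(x)$.
The coordinates of $\beta$ are invariant, hence definable over our parameters.
Thus $\beta$ factors through $|f|$ for some tuple $f$ in $\OO(V)$.

Suppose that $x,y \in Y(L)$ have the same image under $|f|$.
Then $\alpha(x)$ and $\alpha(y)$ lie in the same $\Pi$-orbit.
Their coordinates are real or infinite, so some automorphism over the
parameters maps $\alpha(x)$ to $\alpha(y)$, and hence $x$ to $y$.
This means $\pi(x) = \pi(y)$ and proves~(3).
Finally, the preimage of $O$ in $(Y \cap \widehat{W})(L)$ is open and
nonempty, so it contains a definable set of dimension $\dim W$.
As $|f|$ has finite fibres on $Y$, we obtain~(4).
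\end{proof}

We call $(\Upsilon,f)$ a {\em local skeleton}.
The tuple $f$ may be enlarged at will.
We always assume that it contains generators of the ideals of the
irreducible components of $V$.
By~(2), tame functions map $\Upsilon$, and any subset of it defined by tame
conditions, onto real semialgebraic sets of dimension at most $\dim V$.

The rigidity property below is a topological form
of~\cite[Prop.~8.3.1]{HL}.
We derive it using the preimages of the standard skeleton of a torus,
which were studied by Ducros~\cite{Du1}.
Let $W$ be an integral affine $k$-scheme of finite type and dimension $n$,
and let $g = (g_1, \ldots, g_n)$ be a tuple in $\OO(W)$.
Denote by $M(g)$ the set of all $x \in W^{\an}$ at which no $g_a$
vanishes and
\begin{equation}\label{monomial}
\Bigl| \sum c_u g^u \Bigr|(x) \; = \; \max_u \, |c_u| \, |g^u|(x)
\end{equation}
holds for all polynomials $\sum c_u T^u$ over $k$.
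This set is closed in $\{g_1 \cdots g_n \ne 0\}$.
Its points lie over the generic point of $W$, because the $g_a(x)$ are
algebraically independent over $k$.
Hence, by shrinking $W$, we can define $M(g)$ also for tuples of
rational functions.

\begin{lemma}\label{monomiallemma}
Let $W$ and $g \in \OO(W)^n$ be as above.
\begin{enumerate}
\item If $x \notin M(g)$ holds and no $g_a$ vanishes at $x$, then $|g|$
  maps some neighbourhood of $x$ into a finite union of hypersurfaces
  $\{c x^u = c' x^v\}$ of $\RR_{>0}^n$.
\item If $\Omega \subset W^{\an}$ is open, then every deformation $h$ of
  $\Omega$ preserving $|g|$ fixes $\Omega \cap M(g)$.
\end{enumerate}
\end{lemma}

\begin{proof}
In~(1), the left hand side of~(\ref{monomial}) is strictly smaller than the
right hand side for some polynomial.
This persists near $x$, and it forces two different terms to have the same
nonzero absolute value.

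For~(2), we may assume $M(g) \ne \emptyset$.
Then $g \colon W \to \AA^n$ is dominant, hence finite and flat over a
dense open subset of $\AA^n$.
The analytification of this subset contains the set of Gauss points, which is
homeomorphic to $\RR_{>0}^n$ and has preimage $M(g)$.
Finite flat morphisms of analytic spaces are
open~\cite[Prop.~3.2.7]{Be93}.
Thus $|g| \colon M(g) \to \RR_{>0}^n$ is open and has finite fibres.

Now let $x \in \Omega \cap M(g)$ and $y := h(t,x)$.
Any neighbourhood of $y$ contains $h(t,N)$ for some neighbourhood $N$ of $x$.
So its image under $|g|$ contains $|g|(N)$, which has nonempty interior.
By~(1), we have $y \in M(g)$.
Hence the trajectory of $x$ lies in a finite set, and is constant.
\end{proof}

\begin{proposition}\label{rigid}
Let $(\Upsilon,f)$ be a local skeleton in $V^{\an}$.
\begin{enumerate}
\item Let $W \subset V$ be an irreducible component of dimension $n$.
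  The points lying in $M(g) \subset W^{\an}$ for some subtuple $g$ of $f$
  of length $n$ are dense in $\Upsilon \cap W^{\an}$.
\item If $\Omega \subset V^{\an}$ is open, then every deformation of $\Omega$
  preserving $|f|$ fixes $\Omega \cap \Upsilon$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $C$ be a compact neighbourhood of a point in the locally compact space
$\Upsilon \cap W^{\an}$.
By Prop.~\ref{HLinput}~(4), there is a subtuple $g$ of length $n$ such that
$|g|(C)$ contains a closed ball $B \subset \RR_{>0}^n$.
If the compact set $C \cap |g|^{-1}(B)$ did not meet $M(g)$, then
Lemma~\ref{monomiallemma}~(1) would cover $B$ by finitely many hypersurfaces.
This proves~(1).

A deformation as in~(2) preserves each $W^{\an}$, and its set of fixed
points is closed in $\Omega$.
So~(2) follows from~(1) and Lemma~\ref{monomiallemma}~(2).
\end{proof}

Finally, we fix our cut-off functions.
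A point $v \in V^{\an}$ has a neighbourhood basis of compact
semialgebraic sets
$$
N(u,\kappa) :=
\bigl\{ x \in V^{\an}; \;
\bigl| |u_a|(x) - |u_a|(v) \bigr| \le \kappa \text{ for all } a \bigr\},
$$
with suitable tuples $u$ in $\OO(V)$ and $\kappa > 0$.
Writing $|u_a|_c := \max(|u_a|,c)$, we associate with such a set the function
\begin{equation}\label{bump}
\varphi(x) :=
\min \Bigl( 3, \; \frac{6}{\kappa} \,
\max_a \bigl| |u_a|_{\kappa/2}(x) - |u_a|_{\kappa/2}(v) \bigr| \Bigr).
\end{equation}
It is continuous and tame, vanishes at $v$, and equals $3$ outside
$N(u,\kappa)$.

\section{Schemes and algebraic spaces}
\label{algsec}

In this section, $\XX$ is a separated algebraic space of finite type over $k$.
By Conrad and Temkin~\cite{CT}, it has an analytification $\XX^{\an}$, which is
a Hausdorff $k$-analytic space.
Analytification commutes with fibre products and takes \'etale morphisms
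to \'etale morphisms.
We call a subset of $\XX^{\an}$ {\em semialgebraic\/} if its preimage in
$V^{\an}$ is so for every \'etale $V \to \XX$ with $V$ affine.
For schemes, this is the usual notion.

\begin{theorem}\label{algebraic}
Let $\cS$ be a finite family of semialgebraic subsets of $\XX^{\an}$.
\begin{enumerate}
\item There is a strong deformation retraction of $\XX^{\an}$ onto a compact
  subset $\Sigma$ which preserves all $S \in \cS$.
  Moreover, $\Sigma$ has a finite triangulation of dimension at most
  $\dim \XX$ in which each $S \cap \Sigma$ is a union of open simplices.
\item If $\XX$ is proper, then one can achieve in addition that every
  trajectory lies in a member of a given open cover of $\XX^{\an}$.
\end{enumerate}
\end{theorem}

By a {\em chart\/} at $x \in \XX^{\an}$ we mean an \'etale morphism
$p \colon V \to \XX$ with $V$ affine, together with a compact neighbourhood
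$K = N(u,\kappa)$ of a point $v \in V^{\an}$ over $x$, such that $p^{\an}$
is an open embedding on some open neighbourhood of $K$.
We identify $K$ with its image.

Every point has arbitrarily small charts.
For a scheme, take an affine open $V \subset \XX$.
In general, $x$ defines by \'etale descent a morphism
$\Spec(\HH(x)) \to \XX$, where $\HH(x)$ is the completed residue field.
It factors through an affine scheme $V$ \'etale over $\XX$,
see~\cite[Thm.~II.6.4]{Kn}.
This gives $v \in V^{\an}$ over $x$ with $\HH(v) = \HH(x)$, and $p^{\an}$ is
a local isomorphism at such a point by~\cite[Thm.~3.4.1]{Be93}.

The proof of the theorem needs that tame functions can be carried from
one chart to another:

\begin{lemma}\label{transport}
Let $(V,p,K)$ and $(V',p',K')$ be charts, and let $\psi$ be a tame function on
$(V')^{\an}$.
Extend $\psi\vert_{K'}$ by zero to $\XX^{\an}$.
Then the pullback of this extension to $V^{\an}$ is tame.
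\end{lemma}

\begin{proof}
It suffices to treat $\psi = |f|$ with $f \in \OO(V')$, including $f = 1$.
The fibre product $R := V \times_{\XX} V'$ is an affine scheme, and its
projections $q,q'$ are \'etale.
Represent $x \in V^{\an}$ by a point $a \in V(L)$, where $L$ is a complete,
algebraically closed and nontrivially valued extension of $k$.
The points of $(V')^{\an}$ having the same image in $\XX^{\an}$ as $x$ are
precisely those represented by $q'(r)$, where $r$ runs through the finite set
$q^{-1}(a) \subset R(L)$.
At most one of these points lies in $K'$.
So the value of the pullback at $x$ is
$$
\max \{ \, |f(q'(r))| ; \; r \in q^{-1}(a), \ q'(r) \in K' \, \},
$$
where $\max \emptyset := 0$.
Since $K'$ is semialgebraic, this is a definable function of $a$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{algebraic}]
Suppose first that $\XX$ is proper.
Then $X := \XX^{\an}$ is compact.
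For every chart, the function~(\ref{bump}) on $K$, extended by the value $3$,
is continuous on $X$.
Choose finitely many charts $(V_i,p_i,K_i)$, each $K_i$ lying in a member of
the given cover, such that the resulting functions $\varphi_i$
satisfy~\ref{nested}~(a).
The set $U_i = \{\varphi_i < 3\} \subset K_i$ is open both in $X$ and in
$V_i^{\an}$.

We choose local skeleta $(\Upsilon_i', f_i)$ in $V_i^{\an}$ by induction
on $i$.
Apply Prop.~\ref{HLinput} to the function~(\ref{bump}) of the $i$-th
chart and to the pullbacks of the following functions on $X$:
\begin{itemize}
\item the functions $\varphi_1, \ldots, \varphi_m$,
\item the characteristic functions of the $S \in \cS$,
\item for $j < i$, the coordinates of $|f_j|$ on $K_j$, extended by zero.
\end{itemize}
All of these are tame, by Lemma~\ref{transport} and the assumption on $\cS$.
The resulting deformation restricts to a strong deformation retraction
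$h_i$ of $U_i$ onto $\Upsilon_i := \Upsilon_i' \cap U_i$, and
\ref{nested}~(b) holds.

For $j < i$, the map $h_i$ restricts to a deformation of $U_i \cap U_j$
preserving $|f_j|$.
View this set as an open subset of $V_j^{\an}$.
By Prop.~\ref{rigid}~(2), the deformation $h_i$ fixes $\Upsilon_j \cap U_i$.
Since $h_i$ ends in $\Upsilon_i$, we obtain~\ref{nested}~(c).

To verify~\ref{nested}~(d), consider
\begin{equation}\label{embedding}
e := \bigl( \varphi_1, \ldots, \varphi_m, \;
(3-\varphi_1)|f_1|, \ldots, (3-\varphi_m)|f_m| \bigr),
\end{equation}
where $(3-\varphi_j)|f_j|$ is zero outside $U_j$.
This map is continuous on $X$, because $|f_j|$ is bounded on $K_j$.
Suppose $e(x) = e(y)$ with $x \in Q_j$, $y \in Q_i$ and $j \le i$.
Then $\varphi_i(x) = \varphi_i(y) \le 2$ holds, so $x$ lies in $\Upsilon_i$
by~(c).
As $|f_i|$ is injective on $\Upsilon_i$, we get $x = y$.
Thus $e$ is injective on $P$.
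By Lemma~\ref{transport}, its coordinates are tame in every chart.
Hence $e(Q_i)$ and $e(S \cap Q_i)$ are semialgebraic of dimension at most
$\dim \XX$.
Theorem~\ref{glue} and the triangulation theorem now settle the proper case.

In general, $\XX$ is a dense open subspace of a proper algebraic space
$\overline{\XX}$, by Nagata's theorem in the form~\cite[Thm.~1.2.1]{CLO}.
The set $\XX^{\an}$ and the members of $\cS$ are semialgebraic in
$\overline{\XX}{}^{\an}$.
Apply the proper case to this family, and let $\overline{\Sigma}$ be the
resulting compact real semialgebraic set.
Then $\XX^{\an}$ retracts, preserving $\cS$, onto
$\overline{\Sigma} \setminus B$, where
$B := \overline{\Sigma} \setminus \XX^{\an}$ is closed and semialgebraic.

If $B$ is empty, we are done.
Otherwise, by Hardt's theorem, the distance to $B$ is trivial over some
interval $(0,\delta]$, compatibly with $\cS$.
Contracting this interval to $\delta$ retracts $\overline{\Sigma} \setminus B$
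onto the compact semialgebraic set of points at distance at least $\delta$
from $B$, and it preserves $\cS$.
\end{proof}

\begin{corollary}\label{subsets}
Every semialgebraic subset $S \subset \XX^{\an}$ has a skeleton.
\end{corollary}

\begin{proof}
By the theorem, $S$ admits a strong deformation retraction onto a union
$S \cap \Sigma$ of open simplices.
Write its points in the barycentric coordinates of the barycentric subdivision.
Shrink linearly to zero the coordinates of those barycentres that are not in
$S$, and renormalize.
This is a strong deformation retraction of $S \cap \Sigma$ onto the full
subcomplex spanned by the barycentres lying in $S$.
\end{proof}

\section{Smooth analytic spaces}
\label{smoothsec}

We turn to spaces that are only locally algebraic.
Recall that $x \in X$ is an {\em Abhyankar point\/} if the transcendence degree
of the residue field extension of $\HH(x)/k$ and the rational rank of
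$|\HH(x)^*|/|k^*|$ add up to $\dim_x X$.
The points of the sets $M(g)$ have this property.

\begin{theorem}\label{smooth}
Let $X$ be a compact Hausdorff $k$-analytic space in which every point has a
neighbourhood isomorphic to an analytic domain of a smooth $k$-analytic space.
Let $\cS$ be a finite family of compact analytic domains in $X$.
\begin{enumerate}
\item The space $X$ has a skeleton of dimension at most $\dim X$ consisting of
  Abhyankar points.
\item One can achieve that the deformation preserves all $S \in \cS$, and that
  every trajectory lies in a member of a given open cover of $X$.
\end{enumerate}
\end{theorem}

A smooth analytic space is locally isomorphic to open subsets of
analytifications of smooth varieties, see~\cite[Introduction]{Du2}.
So every point of $X$ has arbitrarily small neighbourhoods $K$ that are
isomorphic to compact analytic domains of some $V^{\an}$, where
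\begin{equation}\label{standard}
V = \Spec \bigl( k[z_1, \ldots, z_n, y_1, \ldots, y_r]/(P_1, \ldots, P_r) \bigr)
\end{equation}
is integral and $\det(\partial P_a / \partial y_b)$ is invertible on $V$.
In this section, a {\em chart\/} is such a pair $(V,K)$.

An analytic function can be replaced by an algebraic one without changing its
absolute value only away from its zeroes.
Therefore we use a smaller class of functions, and we shall move the local
skeleta away from the zeroes.
We call a function on $V^{\an}$ {\em robust\/} if it is a real semialgebraic
function of finitely many truncated absolute values $|g_a|_c = \max(|g_a|,c)$,
where $g_a \in \OO(V)$ and $c > 0$.
The number $c$ may always be decreased.
Robust functions are tame.

\begin{lemma}\label{approx}
Let $(V,K)$ and $(V',K')$ be charts.
\begin{enumerate}
\item The characteristic function of any compact analytic domain
  $A \subset V^{\an}$ is robust.
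\item Given finitely many invertible analytic functions $u_a$ on such an $A$,
  there is a finite cover of $A$ by affinoid domains on each of which
  $$
  u_a = \frac{g_a}{g_a'} \, (1 + w_a),
  \qquad |w_a| < 1,
  $$
  holds with $g_a, g_a' \in \OO(V)$ having no zeroes on that domain.
\item Let $\psi$ be robust on $(V')^{\an}$. The function on $K$ equal to $\psi$
  on $K \cap K'$ and to zero elsewhere is the restriction of a robust function
  on $V^{\an}$.
\end{enumerate}
\end{lemma}

\begin{proof}
For large $R$, the set $A$ lies in the affinoid domain $D \subset V^{\an}$ on
which all $|z_a|$ and $|y_b|$ are at most $R$.
By the Gerritzen--Grauert theorem~\cite{Te}, it is a finite union of rational
domains
$$
A' = \{ x \in D; \; |p_s|(x) \le r_s |p_0|(x) \text{ for } s = 1, \ldots, l \},
$$
where $r_s > 0$, and $p_0, \ldots, p_l$ have no common zero on $D$.
Since $\OO(V)$ is dense in $\OO(D)$, we may take the $p_s$ in $\OO(V)$.
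On $A'$, the function $|p_0|$ has a lower bound $c_0 > 0$.
Add the condition $|p_0| \ge c_0$ to the description of $A'$.
Then truncating all absolute values at a sufficiently small $c$ does not change
the set.
This gives~(1).
Assertion~(2) follows, because $\OO(V)[1/p_0]$ is dense in $\OO(A')$.

For~(3), it suffices to treat $\psi = |g|_c$.
The sets $K \cap K'$ and $A := K \cap K' \cap \{|g| \ge c\}$ are compact analytic
domains in $K$, and $g$ is invertible on $A$.
On each piece of a cover as in~(2), the function $\psi$ is a quotient of two
absolute values of elements of $\OO(V)$, both bounded away from zero.
On $(K \cap K') \setminus A$, it equals $c$.
We conclude by~(1).
\end{proof}

The next lemma is a version of the inflation homotopy of~\cite[Ch.~10]{HL}.
It replaces a point by the Gauss point of a small polydisc around it.

\begin{lemma}\label{inflation}
Let $V$ be as in~(\ref{standard}), let $D \subset V^{\an}$ be compact, $f$ a tuple
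in $\OO(V)$, and $c > 0$.
Then there is a continuous map $\imath \colon I \times D \to V^{\an}$ such that
$\imath(0,x) = x$ holds, all $|f_a|_c$ are constant along $\imath(\cdot,x)$, and
$\imath(1,x)$ lies over the generic point of~$V$.
\end{lemma}

\begin{proof}
Since $z \colon V \to \AA^n$ is \'etale, there is a Taylor homomorphism
$$
\OO(V) \to \OO(V)[[T_1, \ldots, T_n]],
\qquad
g \mapsto \sum \partial_u(g) T^u,
$$
with $\partial_0 = {\rm id}$, sending $z$ to $z+T$, and $y$ to some $y+Y$.
After multiplication by the inverse Jacobian, the equations $P(z+T,y+Y) = 0$ read
$Y = H(T,Y)$.
Here $H$ is polynomial over $\OO(V)$, and each of its monomials involves $T$ or
has degree at least two in $Y$.

Let $B \ge 2$ bound the coefficients of $H$ on $D$, and use the seminorm
$\max_u \sup_D |a_u| \, B^{-3|u|}$ on series $\sum a_u T^u$.
Then $Y \mapsto H(T,Y)$ is a contraction of the ball of radius $B^{-2}$.
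Hence all Taylor series converge for the radius $B^{-3}$, uniformly on~$D$.
For $0 \le \varrho \le B^{-3}$ and $x \in D$, the formula
$$
|g|(x_{\varrho}) := \max_u \, |\partial_u(g)|(x) \, \varrho^{|u|}
$$
thus defines a point $x_{\varrho} \in V^{\an}$, depending continuously on
$(\varrho,x)$, and $x_0 = x$ holds.

Choose $\varrho > 0$ so small that for each $g = f_a$ all terms with $u \ne 0$ are
less than $c$ on $D$, and put $\imath(t,x) := x_{t\varrho}$.
Then the $|f_a|_c$ are preserved.
The Taylor map $\OO(V) \to \HH(x)[[T]]$ is the map to the completed local ring of
$V_{\HH(x)}$ at the rational point given by $x$.
It is flat, hence injective, as $\OO(V)$ is a domain.
So $x_{\varrho}$ lies over the generic point.
\end{proof}

\begin{proposition}\label{truncated}
Let $(V,K)$ be a chart, and let $C \subset K$ be a compact subset of a finite
union of sets $M(g)$, where the $g$ are $n$-tuples of rational functions on $V$.
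Given finitely many robust functions, there are a local skeleton $(\Upsilon,f)$ in
$V^{\an}$ and $\varepsilon > 0$ such that the compact set
$$
\Delta := \Upsilon \cap K \cap \Bigl\{ \prod\nolimits_a |f_a| \ge \varepsilon \Bigr\}
$$
has the following properties:
\begin{enumerate}
\item It contains $C$, and is covered by the sets $M(g)$, where $g$ runs through the
  subtuples of $f$ of length $n$.
\item There is a strong deformation retraction of $K$ onto $\Delta$ preserving
  the given functions.
\end{enumerate}
\end{proposition}

\begin{proof}
Add the characteristic function of $K$ to the given functions.
Choose $h$ and $(\Upsilon,f)$ by Prop.~\ref{HLinput} such that $h$ preserves these
functions, and also the absolute values of numerators and denominators of the
rational functions in the statement.
By Lemma~\ref{monomiallemma}~(2), the deformation $h$ fixes $C$.
Thus $C \subset \Upsilon$ holds.

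Enlarge $f = (f_1, \ldots, f_N)$ and choose $c > 0$ such that $f$ contains the
$z_a$ and $y_b$, and the given functions depend only on the $|f_a|_c$.
Discard the zero entries of $f$.
Then no $f_a$ vanishes on $C$, so $C \subset \Delta$ holds for small $\varepsilon$.
The rest of~(1) follows from Prop.~\ref{rigid}~(1), because each $M(g)$ is closed
where no $f_a$ vanishes.

For~(2), we first retract
$Z := \Upsilon \cap K \cap \{f_1 \cdots f_N \ne 0\}$ onto $\Delta$.
The map $|f|$ embeds the compact set $\Upsilon \cap K$.
So the coordinates $x_a := -\log |f_a|$ identify $Z$ with a finite union of closed
polyhedra in $\RR^N$, on which all $x_a$ are bounded below.
Put $\gamma := -\log c$.
Subdivide the closed cone over $Z \times \{1\} \subset \RR^N \times \RR$ into a
simplicial fan, such that each cone lies on one side of each hyperplane
$x_a = \gamma x_{N+1}$.
Choose generators of the rays at height $1$ or $0$.
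Those at height $0$ have nonnegative coordinates.

Collecting the two kinds of generators writes each $x \in Z$ continuously as
$x = v + w$.
Here $v$ ranges in a compact set, $w$ has nonnegative coordinates, and the points
$v + sw$, where $s \in I$, lie in $Z$ and in a common cone.
Along this segment $\min(x_a,\gamma)$ is constant:
if the cone lies in $\{x_a \le \gamma x_{N+1}\}$, then $w_a = 0$, and otherwise
$x_a \ge \gamma$ holds throughout.

Let $\lambda$ be the sum of the coordinates, and take $\varepsilon$ so small that
$\mu := -\log \varepsilon$ exceeds the maximum of $\lambda(v)$.
Decrease $s$ linearly from $1$ to
$\min(1, (\mu - \lambda(v))/\lambda(w))$, which is read as $1$ for $w = 0$.
This is a strong deformation retraction of $Z$ onto
$Z \cap \{\lambda \le \mu\} = \Delta$, and it preserves the $|f_a|_c$.

Now choose $0 < c' \le c$ and $R$ such that all $|f_a|$ are greater than $c'$ on
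$\Delta$ and less than $R$ on $K$.
Apply Lemma~\ref{inflation} to $f$, $c'$ and the compact set $D$ where all
$|f_a|$ are at most $R$.
The map $\imath$ preserves the given functions, so it restricts to a deformation
of $K$.
It also restricts to a deformation of the open set where $c' < |f_a| < R$ holds
for all $a$, and there it preserves $|f|$.
By Prop.~\ref{rigid}~(2), it fixes $\Delta$.

Run first $\imath$ on $K$, and then $h$.
By Prop.~\ref{HLinput}~(1), this ends in $Z$.
Appending the retraction of $Z$ onto $\Delta$ gives~(2).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{smooth}]
For $x \in X$, choose a chart $(V,K)$ such that $K$ is a neighbourhood of $x$
lying in a member of the given cover.
Choose a neighbourhood $N(u,\kappa)$ of $x$ in $V^{\an}$ whose intersection with
$K$ lies in the interior of $K$ in $X$.
The function~(\ref{bump}) is robust, and its restriction to $K$ extends
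continuously to $X$ by the value $3$.
By compactness, we obtain finitely many charts $(V_i,K_i)$ and functions
$\varphi_i$ satisfying~\ref{nested}~(a).
By Lemma~\ref{approx}, the $\varphi_j$ and the characteristic functions of the
$S \in \cS$ are given on each $K_i$ by robust functions.

We construct by induction sets $\Delta_i \subset K_i$ and tuples $f_i$ as in
Prop.~\ref{truncated}, together with a lower bound $c_i > 0$ for the coordinates
of $|f_i|$ on $\Delta_i$.
Let $j < i$ with $K_j \cap K_i \ne \emptyset$; then $V_j$ and $V_i$ have the same
dimension.
The part of $K_j \cap K_i$ where all coordinates of $|f_j|$ are at least $c_j$ is a
compact analytic domain in $V_i^{\an}$, and it contains $\Delta_j \cap K_i$.
By Lemma~\ref{approx}~(2), on the pieces of a finite cover of this domain, the
entries of $f_j$ agree with rational functions on $V_i$ up to factors $1 + w$ with
$|w| < 1$.

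Such factors do not affect condition~(\ref{monomial}).
So, by Prop.~\ref{truncated}~(1), the compact set
$$
C_i := (\Delta_1 \cup \ldots \cup \Delta_{i-1}) \cap K_i
$$
lies in a finite union of sets $M(g)$ with tuples $g$ of rational functions on $V_i$.
Now Prop.~\ref{truncated} provides $\Delta_i \supset C_i$, and a strong deformation
retraction of $K_i$ onto $\Delta_i$ which preserves all $\varphi_j$ and all
$S \in \cS$.

Restrict this deformation to $U_i$, and put $\Upsilon_i := \Delta_i \cap U_i$.
Then~\ref{nested}~(b) and~(c) hold.
For~(d), use the map~(\ref{embedding}), with the coordinates of $|f_j|$ truncated at
$c_j$.
Truncation changes nothing on $\Delta_j$, so this map is injective on $P$ by the
same argument as before.
By Lemma~\ref{approx}~(3), its coordinates are robust in every chart.
Since $Q_i$ and $S \cap Q_i$ are subsets of a local skeleton defined by tame
conditions, their images are semialgebraic of dimension at most $\dim X$.

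Thus we have a nested system, and Theorem~\ref{glue} gives the desired deformation.
Its image lies in the union of the $\Delta_i$, and hence consists of Abhyankar
points.
\end{proof}

\end{document}
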